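\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Pro}[Th]{Proposition}
\newtheorem{Lem}[Th]{Lemma}
\theoremstyle{remark}
\newtheorem{Rq}[Th]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hy}{\mathbb{H}^2}
\newcommand{\ep}{\epsilon}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\title{Logarithmic acceleration and universal asymptotics for the two-dimensional Vlasov-Maxwell system with small data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the large time behavior of small solutions to the one-species relativistic Vlasov-Maxwell system in the plane. The data are compactly supported up to a Coulomb tail, and no symmetry is assumed. In contrast with higher dimensions, the momenta of the particles grow like $\log t$. The distribution of $p/\log t$ converges to an explicit limit which depends only on the total charge, and the density decays faster than for free transport by a logarithmic factor. We use hyperboloidal coordinates to reduce the problem to a damped system on the hyperbolic plane, on which the plasma relaxes to a uniformly charged expanding disc.
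\end{abstract}

\tableofcontents

\section{Introduction}

We consider a collisionless plasma in $\R^2$, made of particles of mass and charge $1$. For $p\in\R^2$ let $p^0=\sqrt{1+|p|^2}$ and $\widehat p=p/p^0$. We write $v^\perp=(v_2,-v_1)$, $\nabla^\perp B=(\nabla B)^\perp$ and $\curl E=\partial_1E_2-\partial_2E_1$. The particle density $f(t,x,p)\geq0$, the electric field $E(t,x)\in\R^2$ and the magnetic field $B(t,x)\in\R$ solve
\begin{gather}
\partial_tf+\widehat p\cdot\nabla_xf+(E+B\widehat p^{\,\perp})\cdot\nabla_pf=0,\label{VM1}\\
\dv E=\mathcal J^0,\qquad \partial_tE=\nabla^\perp B-\mathcal J,\qquad \partial_tB=-\curl E,\label{VM2}
\end{gather}
where $(\mathcal J^0,\mathcal J)=\int(1,\widehat p\,)f\,dp$. The total charge $Q=\iint f\,dx\,dp$ is conserved.

In the plane, a freely expanding cloud creates a force of size $Q/t$, which is not integrable in time. However small the data, the solution therefore leaves the linear regime when $\log t\sim1/Q$. Our purpose is to describe what happens afterwards.

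\subsection{Previous results on the Vlasov-Maxwell system}

In dimension $3$, global existence and decay for small compactly supported data go back to Glassey-Strauss \cite{GS87}. The support assumptions were removed by Bigorgne \cite{Bhigh,B3d}, in dimensions $n\geq4$ and $n=3$, and by Wang \cite{Wang}. Massless particles in dimension $3$ are treated in \cite{Bmassless}, and large Maxwell fields in \cite{WY,Bmod}. Modified scattering was proved in \cite{Bmod,PB}; see also \cite{MPB} for refined decay rates. In all these results the force is integrable along the characteristics, so that each particle has a limiting momentum. Global regularity for large one-species data in dimension $3$ is the subject of the recent preprint \cite{OAI}.

In dimension $2$, classical solutions are global by the work of Glassey-Schaeffer \cite{GSc}, which Luk-Strain \cite{LS} extended to non compactly supported data. These theorems give no decay. The large time behavior of a reduced model with one space variable is studied in \cite{GPS}. For the non relativistic Vlasov-Poisson system in the plane, we mention the rescalings and Lyapunov functionals of Dolbeault-Rein \cite{DR} and, in the different regime of neutral perturbations of a homogeneous state, the Landau damping theorem of Ionescu-Nguyen \cite{IN}. To our knowledge, the asymptotic behavior of solutions to \eqref{VM1}-\eqref{VM2} without symmetry was open, even for small data.

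\subsection{Previous works behind the method}

Our equations share a feature with those of \cite{Bmassless}. There, the weights $x^\mu p^\nu-x^\nu p^\mu$, which are preserved by the free flow (see also \cite{FJS}), are combined with the null decomposition of the field. Each term of the Lorentz force then contains a good component of the field or a good component of the velocity, and this allows one to follow particles traveling at the speed of light. Our particles are massive, but their speed tends to $1$, and a similar structure appears here in a Lorentz invariant form. In Appendix A of \cite{Bmassless}, the integrability of the radial electric field keeps the momenta under control. In the plane this component is not integrable, and it drives the asymptotics.

We use the following known ideas.
\begin{itemize}
\item The field gains a derivative by integration by parts along characteristics, as in Glassey-Strauss \cite{GS86} and Bouchut-Golse-Pallard \cite{BGP}.
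\item Densities are estimated through Jacobians, as in Bardos-Degond \cite{BD}.
\item Our effective equation is a hyperbolic version of the mean field vortex model of \cite{CRS,LZ}. In Euclidean space, the bound $\rho\leq1/t$ and the convergence to a circular patch are known for this model \cite{LZ,BLL,SV}. These results suggested Section \ref{secshape}.
\item The logarithmic estimate \eqref{sharp} is classical (see \cite{BKM}), but we need its explicit constant.
\end{itemize}

\subsection{Statement of the main result}

It is convenient to prescribe the data at time $t=2R$, where $R$ is the radius of their support. For $|x|<t$ we set $s=\sqrt{t^2-|x|^2}$. Then $y=(t,x)/s$ belongs to the hyperbolic plane $\Hy$, whose area element is denoted by $dy$.

\begin{Th}\label{theorem}
Let $R,\Lambda\geq1$. There exist $Q_0>0$ and $C>0$ with the following property. Let $(f^0,E^0,B^0)$ be smooth data such that $f^0\geq0$, $\dv E^0=\int f^0dp$ and $0<Q\leq Q_0$. Assume the support condition
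$$f^0=0\ \text{ if }\max(|x|,|p|)\geq R,\qquad (E^0,B^0)=\Big(\frac{Q}{2\pi}\frac{x}{|x|^2},0\Big)\ \text{ if }|x|\geq R,$$
and the size condition
$$\|f^0\|_{C^{10}}+\|(E^0,B^0)\|_{C^{10}}\leq\Lambda Q.$$
Then the solution to \eqref{VM1}-\eqref{VM2} is smooth for all $t\geq2R$ and, with $\ep:=Q/2\pi$, it satisfies the following estimates.
\begin{itemize}
\item Pointwise decay: for all $|x|\leq t-R$,
$$\int f\,dp\leq C\,\frac{t}{s^3}\,\frac{\ep}{1+\ep\log s},\qquad |E|+|B|\leq C\,\frac{t}{s^2}\,\frac{\ep}{\sqrt{1+\ep\log s}}.$$
\item Profile of the density: on each hyperboloid with $\lambda:=\ep\log s\geq20$, the function $\rho:=s(t\mathcal J^0-x\cdot\mathcal J)$, whose integral is $Q$, satisfies
$$\int_{\Hy}\Big|\rho-\frac{1}{\log s}\one_{\{t/s\leq\lambda\}}\Big|\,dy\leq CQ\sqrt{\frac{\log\lambda}{\lambda}}.$$
\item Distribution of the momenta: if $\lambda:=\ep\log t\geq20$ and $\psi$ is $1$-Lipschitz on $\R^2$, then
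$$\bigg|\frac1Q\iint\psi\Big(\frac p\lambda\Big)f(t,x,p)\,dx\,dp-\frac1{2\pi}\int_0^1\!\!\int_{\mathbb S^1}\psi(r\omega)\,d\omega\,dr\bigg|\leq C\,\frac{\log\lambda}{\sqrt\lambda}.$$
\end{itemize}
\end{Th}

\begin{Rq}
In the limit, $|p|/\log t$ is uniformly distributed in $[0,Q/2\pi]$ and the direction of $p$ is uniform, whatever the shape of the data. The charge carried by any bounded set of momenta tends to $0$, so the scattering statements of dimension $3$ have no analogue here. Taking $\psi(q)=|q|$, we find
$$\iint p^0f(t,x,p)\,dx\,dp\ \sim\ \frac{Q^2}{4\pi}\log t\qquad\text{as }t\to+\infty.$$
\end{Rq}

\begin{Rq}
Every smooth compactly supported $f^0\geq0$ admits a field $E^0$ with the required tail. It suffices to add, to the field of a radial bump of charge $Q$, a compactly supported solution of a divergence equation. The constraint is linear, so the theorem applies to all small multiples of any nontrivial such data.
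\end{Rq}

\begin{Rq}
By the second estimate, the logarithmic gain in the decay of the density is optimal. We do not claim that the other rates are. The sign of $f$ is essential in the proof, and plasmas with charges of both signs are not covered.
\end{Rq}

\subsection{Strategy of the proof and main difficulties}

In the variables $\tau=\log s+\mathrm{const}$ and $y\in\Hy$, the equations become a Vlasov-Maxwell system with friction. The velocity $u$ of a particle is measured by the conserved weights divided by $s$. The new fields $(e,b)$ are good combinations of the null components of $(E,B)$. Heuristically, friction forces $u\approx e$ and $b\approx0$, which leads to
\begin{equation}\label{darcy}
\partial_\tau\rho+\dv(\rho\nabla\phi)=0,\qquad\Delta\phi=\rho.
\end{equation}
Solutions of \eqref{darcy} satisfy $\tau\rho\leq1$. Conservation of energy bounds the first moment of $\rho$, and the bound is asymptotically the smallest value compatible with $\tau\rho\leq1$. This forces $\rho$ to be close to a uniform disc. We never use \eqref{darcy} itself, but we prove these properties for the true system. Two difficulties arise.

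The first is inertia. The bound on $\rho$ survives only if $\tau|\nabla e|^2$ stays small. Now $\nabla e$ depends logarithmically on the regularity of $\rho$, which deteriorates at the rate $|\nabla e|$. Schematically,
$$\|\nabla e\|_\infty\leq C\|e\|_2+\frac{c_0}{\tau}\int_0^\tau\|\nabla e\|_\infty\,d\tau'.$$
This inequality propagates the decay $\tau^{-1/2}$ when $c_0<1/2$. The positivity of $\rho$ gives $c_0=1/\pi$, up to a small error.

The second is that we need $\|e\|_2$ to decay like $\tau^{-1/2}$, with no loss. On $\Hy$, distant charges create a field which does not decay with the distance, and the closeness of $\rho$ to a disc just fails to give this rate. The plasma damps the field, but not inside vacuum regions, which may sit where the field is largest. We show that the vacuum is transported up the potential $\phi$. Since its area is small and $\phi$ is bounded, it cannot stay for long in a region of strong field.

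\subsection{Structure of the paper}

Section \ref{secnot} contains the notations, the equations on hyperboloids and the decomposition of $f$ into beams. Section \ref{secen} gives an energy estimate and elliptic estimates for $e$. In Section \ref{secnull} we estimate $b$. The bootstrap assumptions are set up in Section \ref{secboot}, and the pointwise ones are improved in Section \ref{secpoint}. In Section \ref{secshape} we show that $\rho$ is close to a disc, and in Section \ref{secW} we improve the $L^2$ bound on $e$. Section \ref{secend} concludes the proof.

\section{Notations and preliminaries}\label{secnot}

\subsection{Basic notations}

We view $(\Hy,g)$ as the unit future hyperboloid of Minkowski space, with coordinates $y=(\cosh\chi,\sinh\chi\cos\theta,\sinh\chi\sin\theta)$. The function $a:=\cosh\chi$ satisfies
$$dy=da\,d\theta,\qquad|\nabla a|=\sinh\chi\leq a,\qquad\nabla^2a=a\,g.$$
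From now on $\nabla$, $\dv$, $\curl$, $\Delta$ and the Lebesgue norms $\|\cdot\|_q$ refer to $\Hy$. Recall that $-\Delta\geq\frac14$ on $L^2(\Hy)$. Endomorphisms such as $\nabla e$ are measured in the operator norm.

We fix a direct orthonormal frame $(X_1,X_2)$ with constant connection coefficients, for instance the usual frame of the half-plane model. Tensors are identified with their components in this frame, and H\"older norms are taken componentwise.

The notation $A_1\lesssim A_2$ means $A_1\leq CA_2$, where $C$ depends only on $R$ and $\Lambda$. We set
$$\ep=\frac Q{2\pi},\qquad\sigma(\tau)=1+\ep\tau,\qquad H(\tau)=\log(2\sigma),\qquad\gamma=\frac18.$$
For $\tau'\leq\tau$ we have $\sigma(\tau)\leq e^{\ep(\tau-\tau')}\sigma(\tau')$. Powers of $\sigma$ can therefore be taken out of convolutions with decaying exponentials, which we do without comment.

\subsection{Weights preserved by the flow and the system on hyperboloids}

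Write $(t,x)=sy$ and $\tau=\log(s/s_0)$, with $s_0$ chosen in Lemma \ref{local}. The Minkowski metric becomes $-ds^2+s^2g$. We decompose the momentum and the current as
$$(p^0,p)=\Gamma(y+u),\qquad(\mathcal J^0,\mathcal J)=s^{-2}(\rho\,y+j),$$
where $u,j\in T_y\Hy$ and $\Gamma=(1-|u|^2)^{-1/2}$. In particular $p^0=\Gamma(a+u\cdot\nabla a)$. The weights $z^{\mu\nu}=x^\mu p^\nu-x^\nu p^\mu$ are constant along free trajectories, and
\begin{equation}\label{weights}
s^2\Gamma^2|u|^2=(z^{01})^2+(z^{02})^2-(z^{12})^2.
\end{equation}

Let $e/s$ and $b/s$ be the electric and magnetic fields measured by the observer $\partial_s$. With $r=|x|$ and the null components $\alpha=E_\theta-B$, $\underline\alpha=E_\theta+B$, their orthonormal components are
\begin{equation}\label{eb}
e_\chi=sE_r,\qquad e_\theta=\frac{(t+r)\alpha+(t-r)\underline\alpha}2,\qquad b=\frac{(t-r)\underline\alpha-(t+r)\alpha}2.
\end{equation}
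The worst component $\underline\alpha$ only appears with the factor $t-r$. We write $F=(e,b)$. In the metric $-ds^2+s^2g$, the Maxwell equations read
\begin{equation}\label{max}
\dv e=\rho,\qquad\partial_\tau e=\nabla^\perp b-j,\qquad\partial_\tau b+b=-\curl e,
\end{equation}
and the characteristics of \eqref{VM1} solve
\begin{equation}\label{char}
\frac{dy}{d\tau}=u,\qquad\frac{\nabla}{d\tau}(\Gamma u)=-\Gamma u+e+b\,u^\perp.
\end{equation}
It follows from \eqref{max} that
\begin{equation}\label{wave}
\partial_\tau^2b+\partial_\tau b-\Delta b=\curl j.
\end{equation}
Thus both the magnetic force and the source of $b$ carry a factor $u$, that is, a conserved weight divided by $s$. This is the null structure that we use.

\subsection{The data on the first hyperboloid}

By finite speed of propagation, $f=0$ and the field is the Coulomb field for $|x|\geq t-R$. Hence, on bounded intervals of $\tau$ and outside a compact subset of $\Hy$,
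\begin{equation}\label{coulomb}
\rho=0,\qquad b=0,\qquad e=\frac{\ep}{\sinh\chi}\nabla\chi.
\end{equation}
Let $\beta_0>0$ be a small absolute constant, fixed in the proof of Lemma \ref{beams}.

\begin{Lem}\label{local}
There exists $s_0=s_0(R)\geq2R$ such that the following holds for $\ep$ small enough. The solution exists on the compact set $\{t\geq2R,\ |x|\leq t-R,\ \tau\leq2\}$, where $f$, $E$ and $B$ are $O(\ep)$ in $C^7$ and the momenta are bounded by $R+1$. Moreover, $|u|\leq\beta_0$ on the support of $f$ at $\tau=0$.
\end{Lem}

\begin{proof}
Subtract from $E$ the field of a fixed radial bump of charge $Q$ supported in $|x|<R$. The unknowns are then compactly supported on bounded time intervals, and the nonlinearity is quadratic. By the standard $H^{10}$ energy estimates (as in \cite{Wo}), on any fixed time interval the solution exists and is $O(\ep)$ once $\ep$ is small enough. On this interval, the momenta and the weights $z^{\mu\nu}$ vary by $O(\ep)$ along characteristics. They are initially bounded in terms of $R$. It remains to choose $s_0$ according to \eqref{weights}, and then $\ep$.
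\end{proof}

The same energy method applies to \eqref{max}-\eqref{char}. It gives a smooth solution on a maximal interval of $\tau$, which can be continued as long as $\|F\|_\infty+\|\nabla F\|_\infty$ stays bounded and $|u|\leq\frac14$ on the support of $f$.

\subsection{Decomposition into beams}

For $\beta\in\R^2$ with $|\beta|\leq\beta_0$, let $\Phi_\beta(\tau,z)$ be the position of the characteristic which starts from $z\in\Hy$ with velocity $\beta^iX_i$ at $\tau=0$. We call this family the beam $\beta$. As long as $\Phi_\beta(\tau,\cdot)$ is a diffeomorphism, it is the flow of a vector field $u_\beta(\tau,y)$. We set
$$D_\beta=\partial_\tau+u_\beta^iX_i,\qquad M_\beta=\nabla u_\beta,\qquad d_\beta=\tr M_\beta,\qquad J_\beta=\det\nabla\Phi_\beta,$$
so that $\partial_\tau\log J_\beta=d_\beta\circ\Phi_\beta$. The operator $D_\beta$ acts on components.

At $\tau=0$, the charge is distributed in phase space according to a measure $\rho_\beta^0(z)\,dz\,d\beta$. Here $\rho^0_\beta\geq0$ is supported in a fixed compact set and $\|\rho^0_\beta\|_{C^1}\lesssim\ep$. This measure is transported by the characteristics, so that
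\begin{equation}\label{decomp}
\rho=\int\rho_\beta\,d\beta,\qquad j=\int\rho_\beta u_\beta\,d\beta,\qquad\rho_\beta\circ\Phi_\beta=\frac{\rho^0_\beta}{J_\beta},\qquad(D_\beta+d_\beta)\rho_\beta=0.
\end{equation}
By \eqref{char},
$$\partial_\tau u_\beta+\nabla_{u_\beta}u_\beta=-\Gamma^{-2}u_\beta+\Gamma^{-1}\big(e-(e\cdot u_\beta)u_\beta+b\,u_\beta^\perp\big).$$
Differentiating this equation and taking components, we obtain
\begin{equation}\label{ode}
D_\beta u_\beta=-u_\beta+e+\mathcal N_1(u_\beta,F),\qquad D_\beta M_\beta=-M_\beta+\nabla e+\mathcal N_2(u_\beta,M_\beta,F,\nabla F).
\end{equation}
The functions $\mathcal N_1$ and $\mathcal N_2$ are smooth, do not depend on $(\tau,y,\beta)$ and vanish to second order at the origin. They contain the connection terms, and $\mathcal N_2$ also contains $-M_\beta^2$ and a curvature term quadratic in $u_\beta$. At $\tau=0$, the components of $M_\beta$ are constants of size $O(|\beta|)$. The map $\Phi_\beta(\tau,\cdot)$ remains a diffeomorphism as long as $M_\beta$ is bounded.

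\section{Energy and pointwise estimates}\label{secen}

\subsection{Energy estimate}

\begin{Pro}\label{energy}
The mean value $\bar a(\tau):=Q^{-1}\int a\rho\,dy$ satisfies $\bar a\leq\frac\sigma2+CH$.
\end{Pro}

\begin{proof}
Let $\Sigma=e\otimes e-\frac12(|e|^2+b^2)g$. By \eqref{max},
$$\partial_\tau\frac{|e|^2+b^2}2+\dv(be^\perp)=-e\cdot j-b^2,\qquad\partial_\tau(be^\perp)+be^\perp=\dv\Sigma-\rho e-bj^\perp.$$
Set $\mathfrak e=\frac a2(|e|^2+b^2)+be^\perp\cdot\nabla a$. Since $\nabla^2a=ag$ and $\tr\Sigma=-b^2$,
$$\partial_\tau\mathfrak e+\dv(abe^\perp-\Sigma\nabla a)=-a\,e\cdot j-(\rho e+bj^\perp)\cdot\nabla a.$$
Along a characteristic, $\frac{d}{d\tau}p^0=a\,e\cdot u+(e+bu^\perp)\cdot\nabla a$. Let $\mathcal E(\tau)$ be the integral of $p^0$ over all particles at time $\tau$. If $\chi_1$ is large enough, the boundary flux is given by \eqref{coulomb}, and
\begin{equation}\label{cons}
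\frac d{d\tau}\Big(\mathcal E+\int_{\chi\leq\chi_1}\mathfrak e\,dy\Big)=\pi\ep^2.
\end{equation}
At $\tau=0$ we have $\mathcal E\lesssim\ep$ and $\int_{\chi\leq\chi_1}\mathfrak e\leq\pi\ep^2\chi_1+C\ep^2$.

Let $\mu(\chi)\in[0,1]$ be the fraction of the charge inside the circle of radius $\chi$ at time $\tau$. We have $\mathfrak e\geq\frac a2e_\chi^2$. Gauss' law and the Cauchy-Schwarz inequality on each circle then give
$$\int_{\chi\leq\chi_1}\mathfrak e\,dy\geq\pi\ep^2\int_0^{\chi_1}\mu^2d\chi\geq\pi\ep^2\chi_1-2\pi\ep^2\int_0^\infty(1-\mu)\,d\chi.$$
The last integral is the mean value of $\chi$, which is at most $\log(2\bar a)$ by Jensen's inequality. Moreover $a+u\cdot\nabla a\leq p^0$, so \eqref{cons} yields
$$\bar a'+\bar a\leq\frac{\mathcal E}Q\leq C+\frac{\ep\tau}2+\ep\log(2\bar a).$$
Integrating, we get first $\sup_{[0,\tau]}\bar a\lesssim\sigma$ and then the result.
\end{proof}

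\subsection{Elliptic estimates}

\begin{Pro}\label{elliptic}
Let $v$ be a vector field on $\Hy$ with $\dv v=\varrho$ and $\curl v=\kappa$. Then
\begin{equation}\label{ell}
\begin{gathered}
\|v\|_\infty\lesssim\|v\|_2+\|(\varrho,\kappa)\|_\infty,\qquad\|\nabla v\|_2\lesssim\|v\|_2+\|(\varrho,\kappa)\|_2,\\
\|\nabla v\|_{C^\gamma}\lesssim\|v\|_2+\|(\varrho,\kappa)\|_{C^\gamma}.
\end{gathered}
\end{equation}
If moreover $\varrho\geq0$, then for all $0<\delta\leq1$,
\begin{equation}\label{sharp}
\|\nabla v\|_\infty\leq\Big(\frac1\pi\|\varrho\|_\infty+C\|\kappa\|_\infty\Big)\log\frac1\delta+C\Big(\|v\|_2+\|(\varrho,\kappa)\|_\infty+\delta^\gamma\|(\varrho,\kappa)\|_{C^\gamma}\Big).
\end{equation}
\end{Pro}

\begin{proof}
The bounds \eqref{ell} are the usual interior estimates, applied on unit balls.

For \eqref{sharp}, we use coordinates $\zeta$ centered at the point considered, in which $g=w|d\zeta|^2$ with $w=(1-|\zeta|^2/4)^{-2}$. The $1$-form $v$ has Euclidean divergence $w\varrho$ and curl $w\kappa$. On $|\zeta|<1$, it is the sum of the Newtonian fields of these two sources, restricted to $|\zeta|<1$, and of a harmonic field. The gradient of the harmonic field at $0$ is $O(\|v\|_2+\|(\varrho,\kappa)\|_\infty)$.

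The source $w\varrho$ contributes a symmetric matrix to $\nabla v(0)$. In polar coordinates $(r,\varphi)$ with axis along a given unit vector, its quadratic form on this vector is
$$\frac{\varrho(0)}2-\frac1{2\pi}\,\mathrm{p.v.}\!\int_0^1\!\!\int_0^{2\pi}w\varrho\,\cos(2\varphi)\,d\varphi\,\frac{dr}r.$$
The part $r<\delta$ is $O(\delta^\gamma\|\varrho\|_{C^\gamma})$, since $\cos2\varphi$ has mean zero. The positive and negative parts of $\cos2\varphi$ both have integral $2$. As $\varrho\geq0$ and $w=1+O(r^2)$, the part $r>\delta$ is at most $\|\varrho\|_\infty(\frac1\pi\log\frac1\delta+C)$ in absolute value. The source $w\kappa$ is treated in the same way, without keeping track of the constant.
\end{proof}

\section{The null structure of the equation for $b$}\label{secnull}

We show here that $b$ has one more derivative than $j$, while keeping the small factor $u$ of the source. Let $\partial$ denote any of $\partial_\tau,X_1,X_2$, and $\partial^{\leq1}b=(b,\partial b)$. We introduce
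$$G:=\int\rho_\beta\big(|u_\beta|+|D_\beta u_\beta|+|D_\beta^2u_\beta|\big)d\beta,\qquad Z(\tau):=\ep+\|\rho_\beta\|_{C^\gamma([0,\tau]\times\Hy;\,L^1(d\beta))}.$$

\begin{Pro}\label{kernel}
Assume that, up to time $\tau$ and for all $\beta$,
\begin{equation}\label{hyp}
|u_\beta|\leq\tfrac14,\qquad|M_\beta|+|D_\beta u_\beta|+|D_\beta^2u_\beta|+|D_\beta d_\beta|\lesssim1,\qquad\rho\lesssim\ep.
\end{equation}
Then
\begin{equation}\label{bholder}
\|\partial^{\leq1}b(\tau)\|_{C^\gamma}\lesssim Z(\tau).
\end{equation}
If $\tau\geq2$, then $b=b^{\rm in}+\sum_{k\leq0}b_k$, where, for $q\in\{2,\infty\}$ and $k<0$,
\begin{gather}
\|\partial^{\leq1}b^{\rm in}\|_q\lesssim\ep(1+\tau)e^{-\tau/2},\label{bin}\\
\|\partial^{\leq1}b_0\|_\infty\lesssim\int_0^\tau e^{-\frac{\tau-\tau'}5}\|G\|_5\,d\tau',\qquad\|\partial^{\leq1}b_0\|_2\lesssim\int_0^\tau e^{-\frac{\tau-\tau'}5}\|G\|_{10/7}\,d\tau',\label{far}\\
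\|\partial^{\leq1}b_k\|_q\lesssim\sup_{[\tau-1,\tau]}\|G\|_q,\qquad\|\partial^{\leq1}b_k\|_\infty\lesssim2^{k\gamma}Z(\tau).\label{near}
\end{gather}
For $k<0$, $b_k(\tau)$ is supported within distance $1$ of the supports of $\rho(\tau')$, $\tau'\leq\tau$.
\end{Pro}

\begin{proof}
For $\tau\leq2$, \eqref{bholder} follows from Lemma \ref{local}. We suppose from now on that $\tau\geq2$.

\medskip
$\bullet$ \textit{Step 1, the decomposition.} Let $\vartheta$ be smooth, with $\vartheta=0$ on $(-\infty,\frac12]$ and $\vartheta=1$ on $[1,\infty)$. Let $b^{\rm in}$ solve \eqref{wave} with the data of $b$ and the source $(1-\vartheta)\curl j$. Conjugation by $e^{\tau/2}$ turns the operator in \eqref{wave} into $\partial_\tau^2-\Delta-\frac14$. By the spectral theorem and Lemma \ref{local},
$$\|b^{\rm in}\|_{H^3}+\|\partial_\tau b^{\rm in}\|_{H^2}\lesssim\ep(1+\tau)e^{-\tau/2}.$$
This gives \eqref{bin}, as well as \eqref{bholder} for $b^{\rm in}$.

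For two points $(\tau,y)$ and $(\tau',y')$ with $\tau'<\tau$, set
$$T=\tau-\tau',\qquad\ell=\min(T,1),\qquad A=\cosh T-1,\qquad\varpi=\cosh T-\cosh\dist(y,y').$$
The operator in \eqref{wave} is $s^2$ times the flat wave operator, and the squared Lorentzian distance between the two points is $2ss'\varpi$. The retarded kernel is therefore $(2\sqrt2\pi)^{-1}e^{-T/2}\varpi_+^{-1/2}$.

Take a smooth partition of unity $(\omega_k)_{k\leq0}$ of $(0,\infty)$. For $k<0$, $\omega_k$ is a dyadic cutoff supported in $[2^{k-1},2^{k+1}]$, and $\omega_0$ is supported in $[\frac12,\infty)$. For a vector field $V$, let
$$b_k[V](\tau,y)=\frac1{2\sqrt2\pi}\iint\omega_k(T)e^{-T/2}\varpi_+^{-1/2}\curl V(\tau',y')\,dy'd\tau'.$$
We define $b_k=\int b_k[\vartheta\rho_\beta u_\beta]\,d\beta$. The support property is clear.

\medskip
$\bullet$ \textit{Step 2, integration by parts along a beam.} Fix $\beta$ and let $D=D_\beta$ act on $(\tau',y')$. In the region $\dist(y,y')\leq T+\ell/10$, the derivatives of order $n$ of $\varpi$, in either point, are $O(A\ell^{-n})$. Indeed, $\cosh\dist(y,y')$ is minus the Minkowski product of $y$ and $y'$, and the Lorentz frame $(y,X_1,X_2)$ solves a linear system with constant coefficients. In the same region,
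$$|D\varpi|\geq\sinh T-\tfrac14\sinh\dist(y,y')\gtrsim A/\ell.$$

Replace for the moment $\varpi_+^{-1/2}$ by $\Theta(\varpi)$, with $\Theta$ smooth and supported in $[0,\infty)$. Moving the curl onto the kernel and differentiating, we find
$$\partial b_k[V]=\iint e^{-T/2}\big(\Theta''(\varpi)h_2+\Theta'(\varpi)h_1\big)\cdot V,\qquad|h_i|\lesssim A^i\ell^{-2},$$
where each further derivative of $h_i$ costs a factor $\ell^{-1}$. We write $\Theta^{(i)}(\varpi)=(D\varpi)^{-1}D\big(\Theta^{(i-1)}(\varpi)\big)$ and integrate by parts, the adjoint of $D$ being $-(D+d_\beta)$. Each step gains a factor $\ell/A$. The derivative falls either on $V$ or on a coefficient, where it costs $\ell^{-1}$ by \eqref{hyp}. Letting $\Theta$ increase to $\varpi_+^{-1/2}$, we obtain
\begin{equation}\label{rep}
\partial b_k[V]=\iint e^{-T/2}\varpi_+^{-1/2}\sum_{i=0}^2c_{k,i}\cdot(D+d_\beta)^iV\,dy'd\tau',\qquad|c_{k,i}|+\ell|\nabla_yc_{k,i}|\lesssim\ell^{i-2}.
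\end{equation}
The coefficients vanish unless $T\in\operatorname{supp}\omega_k$. The same formula holds for $b_k[V]$, with coefficients smaller by a factor $\ell$. By \eqref{decomp},
$$(D+d_\beta)^i(\vartheta\rho_\beta u_\beta)=\rho_\beta D^i(\vartheta u_\beta).$$

\medskip
$\bullet$ \textit{Step 3, Lebesgue estimates.} The kernel $e^{-T/2}\varpi_+^{-1/2}$ is bounded by $\mathcal K:=e^{-T/2}A^{1/4}\varpi_+^{-3/4}$. In polar coordinates around $y$, the area element is $d\varpi\,d\theta$. Hence
$$\|\mathcal K\|_{L^1(dy')}\lesssim\ell,\qquad\|\mathcal K\|_{L^{5/4}(dy')}\lesssim e^{-T/5}.$$
Young's inequality gives \eqref{far} and the first part of \eqref{near}.

Now let $k<0$, so that $\tau'\geq1$ and $\vartheta=1$. If $V$ has constant components, then $\curl V$ is constant and $\partial b_k[V]=0$. In \eqref{rep} we may therefore subtract from $\rho_\beta u_\beta$ its value at $(\tau,y)$. By \eqref{hyp}, $u_\beta$ is uniformly Lipschitz in space and time. After this subtraction and integration in $\beta$, the sum in \eqref{rep} is bounded by
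\begin{equation}\label{sub}
C\big(\ell^{\gamma-2}Z+\ell^{-1}\ep\big)\lesssim\ell^{\gamma-2}Z.
\end{equation}
Together with $|b_k|\lesssim2^k\ep$, this gives the second part of \eqref{near}.

\medskip
$\bullet$ \textit{Step 4, the H\"older estimate.} Let $\dist(y,\tilde y)=\delta\leq\frac1{100}$, and mark with a tilde the quantities computed at $(\tau,\tilde y)$. By \eqref{near}, the terms with $k<0$ and $2^k\leq100\delta$ contribute $O(\delta^\gamma Z)$ to $\partial b(y)-\partial b(\tilde y)$.

For the other terms, $|\varpi-\tilde\varpi|\lesssim\delta A/\ell$ on the union of the two supports. Consequently
$$e^{-T/2}\big|\varpi_+^{-1/2}-\tilde\varpi_+^{-1/2}\big|\lesssim(\delta/\ell)^{1/4}(\mathcal K+\tilde{\mathcal K}),\qquad|c_{k,i}-\tilde c_{k,i}|\lesssim(\delta/\ell)\,\ell^{i-2}.$$
For $k<0$ we subtract the same constant at both points and use \eqref{sub}. This gives the bound $C(2^{-k}\delta)^{1/4}2^{k\gamma}Z$, whose sum is $O(\delta^\gamma Z)$ because $\gamma<\frac14$. Finally, $b_0$ contributes $O(\delta^{1/4}\ep)$, since $\|G\|_5\lesssim\|\rho\|_5\lesssim\ep$. With Step 3, this proves \eqref{bholder}.
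\end{proof}

\section{Bootstrap assumptions and strategy of the proof}\label{secboot}

Let $1\ll K_1\ll K_2$ be two constants depending on $(R,\Lambda)$, to be chosen in this order, and let
$$\nu(\tau):=K_2\,\ep\,\sigma^{-1/2}.$$
Until the end of Section \ref{secW}, implicit constants do not depend on $K_1$ or $K_2$, and $\ep$ is small in terms of $K_2$. In particular $\nu^2\ll\ep^{3/2}\sigma^{-1}$. We consider the largest interval $[0,\tau_*)$ on which the solution exists and satisfies
\begin{align}
\|e\|_2&\leq K_1\ep\,\sigma^{-1/2},\label{B1}\\
\|\nabla e\|_\infty&\leq\nu,\label{B2}\\
\|\partial^{\leq1}b\|_\infty&\leq\nu,\label{B3}\\
\tau\|\rho\|_\infty&\leq2.\label{B4}
\end{align}
By Lemma \ref{local}, $\tau_*>2$. Note that \eqref{B1} and \eqref{B2} imply $\|e\|_\infty\lesssim\nu$. The stretching of the beams will be measured by
\begin{equation}\label{L}
L(\tau):=(1+\sqrt\ep)\int_0^\tau\nu\,d\tau'=2(1+\sqrt\ep)K_2(\sqrt\sigma-1)\leq2(1+\sqrt\ep)\,\tau\nu(\tau).
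\end{equation}
The next lemma collects the immediate consequences of the assumptions.

\begin{Lem}\label{beams}
On $[0,\tau_*)$, the beams are well defined, \eqref{hyp} holds and, for all $\beta,\beta'$,
\begin{gather}
|u_\beta|+|D_\beta u_\beta|+|D_\beta^2u_\beta|\lesssim\nu+e^{-\tau/2},\qquad|u_\beta-u_{\beta'}|\lesssim e^{-\tau/2},\label{u}\\
|M_\beta|\leq L'+Ce^{-\tau/2},\qquad\sigma^{-1}\lesssim J_\beta\lesssim\sigma^C,\label{M}\\
\|\rho\|_q\lesssim\ep\,\sigma^{-1+1/q},\qquad1\leq q\leq\infty.\label{rho}
\end{gather}
Moreover, $\chi\lesssim1+L$ on the support of $\rho$.
\end{Lem}

\begin{proof}
If $\beta_0$ is a small enough absolute constant, a continuity argument in \eqref{ode} gives $|u_\beta|+|M_\beta|\leq C_0(\beta_0e^{-\tau/2}+\nu)$, with $C_0$ absolute. In particular $|\mathcal N_1|+|\mathcal N_2|\lesssim e^{-\tau}+\nu^2$, and the first derivatives of $\mathcal N_1$ and $\mathcal N_2$ are as small as we wish on the relevant range. Duhamel's formula and \eqref{B2} then give the bound on $M_\beta$ in \eqref{M}.

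The difference $v=u_\beta-u_{\beta'}$ solves
$$D_\beta v=-v-v^iX_iu_{\beta'}+\mathcal N_1(u_\beta,F)-\mathcal N_1(u_{\beta'},F),$$
so that $D_\beta|v|\leq-\frac12|v|$.

The trace of \eqref{ode} is
\begin{equation}\label{trace}
D_\beta d_\beta+d_\beta=\rho+\tr\mathcal N_2.
\end{equation}
As $\rho\geq0$, we get $d_\beta\geq-C(e^{-\tau/2}+\nu^2)$, and hence $J_\beta\gtrsim\sigma^{-1}$. By \eqref{decomp}, $\rho\lesssim\ep$ for $\sigma\leq2$. For $\sigma\geq2$ we use \eqref{B4}. Since $\|\rho\|_1=Q$, this proves \eqref{rho}. Going back to \eqref{trace}, we find $|d_\beta|\lesssim e^{-\tau/2}+\ep/\sigma$, so that $J_\beta\lesssim\sigma^C$.

By \eqref{max}, $|\partial_\tau e|\leq|\nabla b|+\rho\lesssim\nu$. The bounds on $D_\beta u_\beta$ and $D_\beta^2u_\beta$ then follow from \eqref{ode}. The bound on the support is obtained by integrating \eqref{u}.
\end{proof}

We will also compare two trajectories, which may belong to different beams. Denote by $[\,\cdot\,]$ the difference between the values of a quantity on the two trajectories at the same time. By \eqref{ode},
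\begin{equation}\label{diff}
\frac d{d\tau}|[M]|\leq-\frac12|[M]|+C\big(|[u]|+|[F]|+|[\nabla F]|\big).
\end{equation}

The rest of the proof has three parts.
\begin{enumerate}
\item We bound the H\"older norm of the beams in terms of $L$. This allows us to improve \eqref{B4}, \eqref{B3} and \eqref{B2}.
\item We prove $L^2$ estimates on $b$ and $\nabla e$, and deduce that $\tau\rho$ is close to the indicator function of a disc.
\item We use this to improve \eqref{B1}. It will follow that $\tau_*=+\infty$.
\end{enumerate}

\section{Improvement of the pointwise bounds}\label{secpoint}

\subsection{Regularity of the beams}

In the next statement it is important that the coefficient of $L$ is exactly $\gamma$.

\begin{Pro}\label{holder}
There exists $m=m(R,\Lambda)$ such that
$$Z(\tau)+\sup_\beta\|\rho_\beta(\tau)\|_{C^\gamma}\lesssim\ep\,\sigma^me^{\gamma L},\qquad\|\nabla F(\tau)\|_{C^\gamma}\lesssim Z(\tau)+\nu.$$
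\end{Pro}

\begin{proof}
The second estimate follows from \eqref{bholder}, \eqref{max}, \eqref{ell} and \eqref{B1}.

Consider two trajectories of the beam $\beta$ which are at distance $\delta$ at time $\tau$. By \eqref{M}, their distance at time $\tau'\leq\tau$ is at most $C\delta e^{L(\tau)-L(\tau')}$. The source term in \eqref{diff} at time $\tau'$ is thus bounded by
$$C\big(Z(\tau')+\nu(\tau')+e^{-\tau'/2}\big)\,\delta^\gamma e^{\gamma L(\tau)-\gamma L(\tau')}.$$
We have $[M]=0$ initially, and $\int_0^\tau\nu e^{-\gamma L}\lesssim1$. Integrating \eqref{diff} twice, we obtain
$$|[\log J_\beta]|(\tau)\lesssim\delta^\gamma e^{\gamma L(\tau)}Y(\tau),\qquad Y(\tau):=1+\int_0^\tau e^{-\gamma L}Z\,d\tau'.$$

We insert this in $\rho_\beta\circ\Phi_\beta=\rho^0_\beta/J_\beta$, using $J_\beta^{-1}\lesssim\sigma$ and $\|\rho^0_\beta\|_{C^1}\lesssim\ep$. For two points $P=(\tau,y)$ and $\tilde P=(\tau,\tilde y)$ at distance $\delta$, we find
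\begin{equation}\label{rhodiff}
|\rho_\beta(P)-\rho_\beta(\tilde P)|\lesssim\delta^\gamma e^{\gamma L}\Big(\ep\sigma+\big(\rho_\beta(P)+\rho_\beta(\tilde P)\big)Y\Big).
\end{equation}
This remains true if $\tilde P$ lies at an earlier time and the spacetime distance is $\delta\leq1$. Indeed, following the beam back from $P$ to the time of $\tilde P$ moves the point by $O(\delta)$ and multiplies $\rho_\beta$ by $1+O(\delta)$.

We integrate \eqref{rhodiff} in $\beta$ and use \eqref{rho}. This gives
$$Z(\tau)\leq C\sup_{[0,\tau]}e^{\gamma L}\big(\ep\sigma+\ep\sigma^{-1}Y\big).$$
If $Z\leq C_*\ep\sigma^me^{\gamma L}$ on $[0,\tau]$, then $Y\leq1+C_*\sigma^{m+1}/(m+1)$. The right hand side is then at most $C(2+\frac{C_*}{m+1})\ep\sigma^me^{\gamma L}$. Taking $m$ and $C_*$ large, we get the bound on $Z$ by continuity. The bound on each $\rho_\beta$ follows from \eqref{rhodiff} and $\rho_\beta\lesssim\ep\sigma$, after increasing $m$.
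\end{proof}

\subsection{The particle density}

We use the beam $\beta=0$ as a reference. It starts at rest, so \eqref{ode} gives $|u_0|+|M_0|\lesssim\nu$. Set
\begin{equation}\label{q}
\mathcal Q:=d_0^2+\tr\mathcal N_2(u_0,M_0,F,\nabla F),\qquad|\mathcal Q|\lesssim|u_0|^2+|M_0|^2+|F|^2+|\nabla F|^2\lesssim\nu^2.
\end{equation}

\begin{Pro}\label{density}
On $[0,\tau_*)$, we have
$$\tau\|\rho\|_\infty\leq1+C\sqrt\ep,\qquad\int(\tau\rho-1)_+\,dy\leq\int_0^\tau\|\mathcal Q\|_1\,d\tau'.$$
\end{Pro}

\begin{proof}
Fix $z\in\Hy$ and write $y_0(\tau)=\Phi_0(\tau,z)$, $J=J_0(\cdot,z)$ and $N(\tau)=\rho(\tau,y_0(\tau))J(\tau)$. We first show that, for an absolute constant $c>0$,
\begin{equation}\label{N}
|N(\tau)-N(\tau')|\lesssim\ep\,e^{-c\tau'},\qquad0\leq\tau'\leq\tau.
\end{equation}
Let $y_\beta$ be the trajectory of the beam $\beta$ such that $y_\beta(\tau)=y_0(\tau)$. By \eqref{u}, \eqref{M} and Gr\"onwall's inequality,
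$$\dist\big(y_\beta(\tau'),y_0(\tau')\big)\lesssim\int_{\tau'}^\tau e^{L(\tau'')-L(\tau')}e^{-\tau''/2}d\tau''\lesssim e^{-\tau'/2}.$$
The velocities of the two trajectories also differ by $O(e^{-\tau'/2})$. For $\ep$ small, any factor $\sigma^Ce^{\gamma L}$, evaluated at $\tau'$, is at most $e^{\gamma\tau'/8}$. By \eqref{diff} and Proposition \ref{holder}, we then have at time $\tau'$
$$|d_\beta(y_\beta)-d_0(y_0)|\lesssim e^{-3\gamma\tau'/8},\qquad|\rho_\beta(y_\beta)-\rho_\beta(y_0)|\lesssim\ep\,e^{-3\gamma\tau'/8}.$$
On the other hand, \eqref{decomp} gives
$$\rho_\beta(\tau,y_0(\tau))J(\tau)=\rho_\beta(\tau',y_\beta(\tau'))J(\tau')\exp\int_{\tau'}^\tau\big(d_0(y_0)-d_\beta(y_\beta)\big)d\tau''.$$
Integrating in $\beta$ and using $J\lesssim\sigma^C$, we obtain \eqref{N} with $c=\gamma/4$. In particular $N\lesssim\ep$.

Let $P=J'+J=(1+d_0)J$. By \eqref{trace},
\begin{equation}\label{P}
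P'=N+\mathcal QJ,\qquad P(0)=J(0)=1.
\end{equation}
By \eqref{q}, $|\mathcal Q|J\leq\ep^{3/2}\sigma^{-1}P$, so that $(\sigma^{\sqrt\ep}P)'\geq\sigma^{\sqrt\ep}N$. We use \eqref{N} and $\sigma(\tau')/\sigma(\tau)\geq\tau'/\tau$ to get
$$\sigma(\tau)^{\sqrt\ep}P(\tau)\geq1-C\ep+N(\tau)\int_0^\tau\sigma^{\sqrt\ep}d\tau'\geq\frac{\tau N(\tau)}{1+\sqrt\ep}\,\sigma(\tau)^{\sqrt\ep}.$$
Hence $\tau\rho=\tau N/J\leq(1+\sqrt\ep)(1+d_0)$, which is the first estimate.

Next, \eqref{P} and \eqref{N} give $P(\tau')\geq1-C\ep+\tau'N(\tau)-\int_0^\tau|\mathcal Q|J$ for $\tau'\leq\tau$. Solving $J'+J=P$, we find
$$J(\tau)\geq1-C\ep+(\tau-1)N(\tau)-\int_0^\tau|\mathcal Q|J\,d\tau'.$$
Since $N\lesssim\ep$, this implies $(\tau\rho-1)_+J=(\tau N-J)_+\leq\int_0^\tau|\mathcal Q|J\,d\tau'$. It remains to integrate in $z$.
\end{proof}

This improves \eqref{B4}.

\subsection{The electromagnetic field}

To sum the pieces $b_k$, we use the elementary bound $\sum_{k<0}\min(A_1,2^{k\gamma}A_2)\lesssim A_1\log(2+A_2/A_1)$. Recall that $L\lesssim K_2\sqrt\sigma$ and $L\leq\tau$. For fixed $c,C>0$ and $\ep$ small, it follows that
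\begin{equation}\label{sum}
\begin{split}
\sum_{k<0}\min\Big(\frac{\ep\nu}\sigma+\ep e^{-c\tau},\ 2^{k\gamma}\ep\sigma^me^{CL}\Big)&\lesssim\frac{\ep\nu}\sigma\Big(K_2\sqrt\sigma+\log\frac1\ep\Big)+\ep(1+\tau)e^{-c\tau}\\
&\lesssim\frac{\ep^{3/2}}\sigma+\ep(1+\tau)e^{-c\tau}.
\end{split}
\end{equation}

\begin{Pro}\label{field}
On $[0,\tau_*)$, we have
$$\|\partial^{\leq1}b\|_\infty\lesssim\frac{\ep^{3/2}}\sigma+\ep e^{-\tau/5},\qquad\|\nabla e\|_\infty\leq\frac45\,\nu+CK_1\ep\,\sigma^{-1/2}.$$
\end{Pro}

\begin{proof}
By \eqref{u} and \eqref{rho},
$$\|G\|_\infty\lesssim\ep\nu\sigma^{-1}+\ep e^{-\tau/2},\qquad\|G\|_5\lesssim\ep\nu\sigma^{-4/5}+\ep e^{-\tau/2}.$$
The first estimate then follows from \eqref{bin}-\eqref{near}, Proposition \ref{holder} and \eqref{sum}.

For the second one, we apply \eqref{sharp} to $e$, with $\kappa=-\partial_\tau b-b$ and $\delta=e^{-L}\sigma^{-(m+1)/\gamma}$. By \eqref{bholder} and Proposition \ref{holder}, $\delta^\gamma\|(\rho,\kappa)\|_{C^\gamma}\lesssim\ep/\sigma$. By the first estimate, $\|\kappa\|_\infty(1+\log\frac1\delta)\lesssim\ep\sigma^{-1/2}$. Using \eqref{rho} and \eqref{B1} for the remaining terms, we obtain
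$$\|\nabla e\|_\infty\leq\frac1\pi\|\rho\|_\infty L+CK_1\ep\,\sigma^{-1/2}.$$
By \eqref{L} and Proposition \ref{density}, the first term is at most $\frac2\pi(1+C\sqrt\ep)\nu\leq\frac45\nu$.
\end{proof}

If $K_2$ is large enough in terms of $K_1$, this improves \eqref{B2} and \eqref{B3}.

\section{$L^2$ estimates and the shape of the plasma}\label{secshape}

\begin{Lem}\label{L2}
On $[0,\tau_*)$, we have
$$|u_\beta-e|\lesssim\frac{\ep^{3/2}}\sigma+e^{-\tau/5},\qquad\|\partial^{\leq1}b\|_2\lesssim\frac{\ep^{3/2}}\sigma+\ep e^{-\tau/6}.$$
\end{Lem}

\begin{proof}
Write $\varsigma=\ep^{3/2}\sigma^{-1}+e^{-\tau/5}$. By $\partial_\tau e=\nabla^\perp b-j$, Proposition \ref{field} and Lemma \ref{beams}, we have $|D_\beta F|+|\mathcal N_1|\lesssim\varsigma$. Since
$$D_\beta(u_\beta-e)=-(u_\beta-e)+\mathcal N_1-D_\beta e,$$
the first estimate follows. By \eqref{ode}, $D_\beta u_\beta$ and $D_\beta^2u_\beta$ are then $O(\varsigma)$ as well. Thus $G\lesssim\rho(|e|+\varsigma)$, and \eqref{B1} and \eqref{rho} give
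$$\|G\|_2\lesssim\frac{\ep\nu}\sigma+\ep e^{-\tau/5},\qquad\|G\|_{10/7}\lesssim\|\rho\|_5\|e\|_2+\varsigma\|\rho\|_{10/7}\lesssim\frac{\ep^{3/2}}\sigma+\ep e^{-\tau/5}.$$
For $k<0$, the support of $b_k$ has area $O(e^{CL})$ by Lemma \ref{beams}. The second bound in \eqref{near} therefore implies $\|\partial^{\leq1}b_k\|_2\lesssim2^{k\gamma}e^{CL}Z$. We conclude with \eqref{bin}-\eqref{near} and \eqref{sum}.
\end{proof}

Let $\mathcal B=\{a\leq\sigma\}$. This disc has area $2\pi\ep\tau=\int\tau\rho\,dy$, and the mean value of $a$ on it is $(1+\sigma)/2$.

\begin{Pro}\label{shape}
On $[0,\tau_*)$, we have
\begin{equation}\label{bath}
\int|\tau\rho-\one_{\mathcal B}|\,|a-\sigma|\,dy\lesssim\sigma H.
\end{equation}
Consequently,
\begin{equation}\label{holes}
\int_{a\leq\sigma/2}|1-\tau\rho|\,dy\lesssim H,\qquad\|\tau\rho-\one_{\mathcal B}\|_1\lesssim\sqrt{\sigma H}.
\end{equation}
\end{Pro}

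\begin{proof}
By \eqref{ell}, \eqref{B1}, \eqref{rho} and Lemma \ref{L2}, $\|F\|_2+\|\nabla F\|_2\lesssim K_1\ep\sigma^{-1/2}$. Along the reference beam, \eqref{ode} gives
$$(|u_0|+|M_0|)(\tau)\lesssim\int_0^\tau e^{-\frac{\tau-\tau'}2}\big(|F|+|\nabla F|\big)(\tau')\,d\tau',$$
and we have $J_0(\tau)\leq e^{(\tau-\tau')/2}J_0(\tau')$. By Minkowski's inequality, $\|u_0\|_2+\|M_0\|_2\lesssim K_1\ep\sigma^{-1/2}$. Hence $\|\mathcal Q\|_1\lesssim K_1^2\ep^2/\sigma$, and Proposition \ref{density} yields
$$\int(\tau\rho-1)_+\,dy\lesssim K_1^2\ep\log\sigma\leq H.$$
We now integrate the identity
$$|\tau\rho-\one_{\mathcal B}|\,|a-\sigma|=(\tau\rho-\one_{\mathcal B})(a-\sigma)+2(\tau\rho-1)_+(\sigma-a)_+.$$
The first term gives $2\pi\ep\tau\big(\bar a-\frac{1+\sigma}2\big)$, which is at most $C\sigma H$ by Proposition \ref{energy}. This proves \eqref{bath}, and the first part of \eqref{holes} follows. For the second part, we split the integral according to whether $|a-\sigma|\leq\sqrt{\sigma H}$ and use \eqref{B4}.
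\end{proof}

\section{The energy bound of the electric field}\label{secW}

\subsection{The electrostatic potential}

Since $\Hy$ is simply connected, the space of $L^2$ vector fields is the orthogonal sum of the $L^2$ gradients and of the closure of $\nabla^\perp C_c^\infty$. Let $\nabla\phi$ be the gradient part of $e$, with $\phi$ of mean zero on $\{\chi\leq1\}$. Then $\Delta\phi=\rho$. We set
$$W:=\|\nabla\phi\|_2^2,\qquad\mathcal R:=j-\rho\nabla\phi.$$

For $\psi\in C_c^\infty$, the spectral gap gives $|\int e\cdot\nabla^\perp\psi|\leq2\|\curl e\|_2\|\nabla\psi\|_2$. Hence $\|e-\nabla\phi\|_2\leq2\|\curl e\|_2$. By \eqref{ell}, Proposition \ref{field} and Lemma \ref{L2},
\begin{equation}\label{R}
\|e-\nabla\phi\|_{L^2\cap L^\infty}\lesssim\frac{\ep^{3/2}}\sigma+\ep e^{-\tau/6},\qquad|\mathcal R|\lesssim\rho\Big(\frac{\ep^{3/2}}\sigma+e^{-\tau/6}\Big).
\end{equation}
As $b$ is compactly supported, $\nabla\partial_\tau\phi$ is the gradient part of $-j$. Therefore
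\begin{equation}\label{W}
\frac12W'=-\int\rho|\nabla\phi|^2-\int\nabla\phi\cdot\mathcal R.
\end{equation}
By \eqref{R} and \eqref{rho}, $\int_0^\tau\|\mathcal R\|_2\,d\tau'\lesssim\ep$. Since $W(0)\lesssim\ep^2$, we obtain
\begin{equation}\label{W0}
W\lesssim\ep^2.
\end{equation}

It remains to obtain decay. In the rest of this section we assume $\sigma\geq16$. Then $\ep\tau$ is comparable to $\sigma$, and the exponential terms in \eqref{R} can be dropped.

\subsection{The field away from the center}

\begin{Lem}\label{outer}
We have
$$\|\nabla\phi\|_{L^2(a\geq\sigma^{1/4})}\lesssim\ep\,\sigma^{-1/2},\qquad\|\nabla\phi\|_{L^2(\sigma^{1/4}\leq a\leq2\sigma^{1/4})}\lesssim\ep\,\sigma^{-11/20}.$$
\end{Lem}

\begin{proof}
The radial field
$$\nabla\phi_0=\frac{\min(a,\sigma)-1}{\tau\sinh\chi}\nabla\chi$$
has divergence $\one_{\mathcal B}/\tau$. It is bounded by $1/\tau$ and equals the Coulomb field outside $\mathcal B$. It therefore satisfies both estimates, and it suffices to bound the gradient of $\psi=\phi-\phi_0$ in $L^2(a\geq\sigma^{1/4})$ by $C\ep\sigma^{-11/20}$.

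Let $n=\tau\rho-\one_{\mathcal B}$. By \eqref{coulomb}, $e-\nabla\phi_0$ has compact support. Hence, whenever $\nabla\varphi\in L^2$,
$$\int\nabla\psi\cdot\nabla\varphi=\int(e-\nabla\phi_0)\cdot\nabla\varphi=-\frac1\tau\int n\varphi.$$
In the variable $\xi=\log\coth(\chi/2)\in(0,\infty)$, the metric is $\sinh^2\!\chi\,(d\xi^2+d\theta^2)$. The Dirichlet integral is conformally invariant, so $\psi$ solves a Neumann problem on the flat half cylinder.

Denote by $\psi_l$ and $n_l$ the Fourier coefficients in $\theta$. For $l\neq0$,
$$\psi_l(\xi)=-\frac1{2|l|\tau}\int_1^\infty\Big(e^{-|l||\xi-\xi(a)|}+e^{-|l|(\xi+\xi(a))}\Big)n_l(a)\,da.$$
For the mode $l=0$, the derivative in $\xi$ is bounded by $\tau^{-1}\int|n_0|\,da$. Set $c_l=\int_1^\infty|n_l|\,da$. The region $a\geq\sigma^{1/4}$ is contained in $\xi\leq C\sigma^{-1/4}$. By H\"older's inequality,
$$\|\nabla\psi\|^2_{L^2(a\geq\sigma^{1/4})}\lesssim\tau^{-2}\sum_lc_l^2\min\big(\sigma^{-1/4},|l|^{-1}\big)\lesssim\tau^{-2}\sigma^{-2/9}\|c\|^2_{\ell^{9/4}}.$$
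We now apply the inequalities of Minkowski and Hausdorff-Young, followed by $|n|\leq2$, H\"older's inequality and Proposition \ref{shape}:
$$\|c\|_{\ell^{9/4}}\lesssim\int_1^\infty\|n(a,\cdot)\|_{L^{9/5}_\theta}\,da\lesssim\Big(\int|n|\,(1+|a-\sigma|)\,dy\Big)^{5/9}\lesssim(\sigma H)^{5/9}.$$
Thus $\|\nabla\psi\|_{L^2(a\geq\sigma^{1/4})}\lesssim\ep\,\sigma^{-5/9}H^{5/9}$. This suffices, since $\frac59>\frac{11}{20}$.
\end{proof}

\subsection{Transport of the vacuum}

\begin{Pro}\label{decayW}
We have $W\lesssim K_1\ep^2\sigma^{-1}$.
\end{Pro}

\begin{proof}
Let $h=1-\tau\rho$, so that $|h|\leq1$, and let $w=K_1\ep\sigma^{-1/2}$. By \eqref{B1}, \eqref{ell}, \eqref{rho} and \eqref{R},
\begin{equation}\label{phi1}
\|\nabla\phi\|_{L^2\cap L^\infty}\lesssim w,\qquad\|\mathcal R\|_2\lesssim\ep^{5/2}\sigma^{-3/2},\qquad\|j\|_{L^2\cap L^\infty}\lesssim\ep\sigma^{-1}w.
\end{equation}

Let $\eta$ be a fixed smooth function of $a\sigma^{-1/4}$ with values in $[0,1]$, equal to $1$ for $a\leq\sigma^{1/4}$ and to $0$ for $a\geq2\sigma^{1/4}$. Then $|\nabla\eta|\lesssim1$ and $|\partial_\tau\eta|\lesssim\ep/\sigma$. The support of $\eta$ lies in $\{a\leq\sigma/2\}$, and it has area $O(\sigma^{1/4})$ and diameter $O(H)$. By \eqref{W}, \eqref{phi1} and Lemma \ref{outer},
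\begin{equation}\label{tW}
\frac1{2\tau}(\tau^2W)'=\int h|\nabla\phi|^2-\tau\int\nabla\phi\cdot\mathcal R\leq\int\eta h|\nabla\phi|^2+CK_1\frac{\ep^2}\sigma.
\end{equation}

We claim that the last integral is essentially a time derivative. Since $\partial_\tau\rho=-\dv j$ and $\rho=\Delta\phi$,
$$\partial_\tau h+\dv(h\nabla\phi)=\tau\dv\mathcal R.$$
With $I:=\int\eta h\phi$, it follows that
\begin{equation}\label{flush}
\int\eta h|\nabla\phi|^2=I'-\int h\,\partial_\tau(\eta\phi)-\int h\phi\,\nabla\eta\cdot\nabla\phi+\tau\int\nabla(\eta\phi)\cdot\mathcal R.
\end{equation}

We have $\Delta\partial_\tau\phi=-\dv j$ and $\|\nabla\partial_\tau\phi\|_2\leq\|j\|_2$. By interior $W^{1,4}$ estimates, the oscillation of $\partial_\tau\phi$ on any unit ball is $O(\|j\|_{L^2\cap L^\infty})$. In view of the normalization of $\phi$ and of \eqref{phi1},
$$|\phi|\lesssim Hw,\qquad|\partial_\tau\phi|\lesssim\ep\sigma^{-1}Hw\qquad\text{on }\operatorname{supp}\eta.$$
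On the same set, \eqref{holes} gives $\|h\|_{L^1}\lesssim H$ and $\|h\|_{L^2}\lesssim\sqrt H$. Hence $|I|\lesssim H^2w$. Using also the second estimate of Lemma \ref{outer} and $\tau|\mathcal R|\lesssim\ep^{3/2}\sigma^{-1}$, we bound the last three terms of \eqref{flush} by constant multiples of
$$\ep\sigma^{-1}H^2w,\qquad\ep\sigma^{-11/20}H^{3/2}w,\qquad\ep^{3/2}\sigma^{-3/4}Hw.$$
Each of them is $O(K_1\ep^2/\sigma)$. Therefore \eqref{tW} becomes
$$(\tau^2W)'\leq2\tau I'+CK_1\ep.$$

We integrate this from the time at which $\sigma=16$, where $\tau^2W\lesssim1$ by \eqref{W0}. Since $|I|\lesssim K_1\ep$, an integration by parts gives $\tau^2W\lesssim K_1\sigma$, which is the result.
\end{proof}

Proposition \ref{decayW}, \eqref{W0} and \eqref{R} give $\|e\|_2\leq C\sqrt{K_1}\,\ep\sigma^{-1/2}$ on $[0,\tau_*)$. This improves \eqref{B1} if $K_1$ is large enough. We fix such a $K_1$, then $K_2$ as required after Proposition \ref{field}, and finally $Q_0$.

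All the bootstrap assumptions are now improved. By Lemma \ref{beams} and the continuation criterion, $\tau_*=+\infty$. Together with Lemma \ref{local} and the Coulomb region, this gives a smooth solution for all $t\geq2R$.

\section{The asymptotic behavior}\label{secend}

From now on, the constants may depend on $K_1$ and $K_2$.

\subsection{Decay and profile}

Recall that $a=t/s$, and that $\sigma$ is comparable to $1+\ep\log s$. We have
$$\mathcal J^0=s^{-2}(a\rho+j\cdot\nabla a)\leq2s^{-2}a\rho,\qquad|E|+|B|\lesssim s^{-1}a\,|F|,$$
the second bound being a consequence of \eqref{eb}. The pointwise estimates of Theorem \ref{theorem} follow from \eqref{rho} and $|F|\lesssim\nu$ when $s\geq s_0$, and from Lemma \ref{local} otherwise.

The function $\rho$ of the theorem is the one defined in Section \ref{secnot}. Since $\log s=\tau+O(1)$ and $\ep\log s=\sigma+O(1)$, the second statement follows from \eqref{holes}.

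\subsection{Distribution of the momenta}

Let $\lambda=\ep\log t\geq20$ and $\tau=\log(t/s_0)$, so that $\sigma=\lambda+O(1)$. At time $t$, a given particle lies on a hyperboloid $\tau_1\leq\tau$, with $\tau-\tau_1=\log a(y(\tau_1))$. By Lemma \ref{beams}, $\tau-\tau_1\lesssim\sqrt\sigma$. Hence $\tau_1\geq\tau/2$, and $|u|\lesssim\nu$ on $[\tau_1,\tau]$.

Between $\tau_1$ and $\tau$, the particle therefore travels a distance $O(\nu(\tau-\tau_1))=O(1)$ in $\Hy$. In particular, the values of $a$ at these two times are comparable. The momentum at time $t$ is the spatial part of $\Gamma(y+u)(\tau_1)$. Denoting by $\vec y\in\R^2$ the spatial part of $y$, we get
$$|p(t)-\vec y(\tau)|\lesssim a\min\big(1,\nu\log(2a)\big),\qquad a=a(y(\tau)).$$
By \eqref{bath}, $Q^{-1}\int_{a\geq2\sigma}a\rho\,dy\lesssim H$. The mean value of $|p(t)-\vec y(\tau)|$ over the particles is thus $O(\sigma\nu H+H)=O(\sqrt\sigma H)$.

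Let $\psi$ be $1$-Lipschitz. We may assume that $\psi(0)=0$, so that $|\psi(\vec y/\lambda)|\leq a/\lambda$. Proposition \ref{shape} gives $\int a\,|\tau\rho-\one_{\mathcal B}|\,dy\lesssim\sigma^{3/2}H$. Consequently,
\begin{align*}
\frac1Q\iint\psi\Big(\frac p\lambda\Big)f(t,x,p)\,dx\,dp&=\frac1{2\pi\ep\tau}\int\psi\Big(\frac{\vec y}\lambda\Big)\tau\rho\,dy+O\Big(\frac H{\sqrt\sigma}\Big)\\
&=\frac1{2\pi(\sigma-1)}\int_1^\sigma\!\!\int_{\mathbb S^1}\psi\Big(\frac{\sqrt{a^2-1}}\lambda\,\omega\Big)d\omega\,da+O\Big(\frac H{\sqrt\sigma}\Big).
\end{align*}
With $a=1+(\sigma-1)r$, we have $\sqrt{a^2-1}/\lambda=r+O(1/\lambda)$. This gives the last statement and concludes the proof of Theorem \ref{theorem}. \qed

\end{document}
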